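\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}{Notation}
\newtheorem{claim}{Claim}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\En}{\mathrm{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\HH}{\mathcal{H}_0}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
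\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\tZ}{\tilde{Z}}
\newcommand{\tS}{\tilde{S}}

\begin{document}

\title{Minimization of Arakelov K-energy in general}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a metrized model of a smooth polarized variety over a number field minimizes the Arakelov K-energy if and only if its reductions are K-semistable and its metric has constant scalar curvature. This is Odaka's arithmetic Yau--Tian--Donaldson conjecture, in the form stated by Hattori and Odaka. Nothing is assumed about the singularities of the reductions or the residue characteristics. We also find the optimal growth rate of the energy at each finite place.
\end{abstract}

\maketitle

\section{Introduction}

Odaka \cite{OFal} attached a real number, the \emph{Arakelov K-energy}, to each metrized integral model of a polarized variety over $\overline{\QQ}$. Its minimum over all models is meant to extend the Faltings height of abelian varieties, so one would like to recognize the minimizing models. A characterization is conjectured in \cite[Conjecture 1.2]{HO}, where one implication is proved for a special class of models. This paper proves both implications in general.

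\begin{Notation}[Arithmetic setup]\label{not.ar}
Let $X_\eta$ be a smooth, geometrically connected projective variety of dimension $n\ge1$ over a number field $F$, and let $L_\eta$ be an ample line bundle on it. A \emph{model} $(X,L)$ over a finite extension $F'$ of $F$ is a normal flat projective $\OO_{F'}$-scheme with an ample $\QQ$-line bundle, whose generic fiber is identified with $(X_\eta,L_\eta)_{F'}$. Thus every exponent is allowed, as for test configurations. The Weil divisor $K_{X/\OO_{F'}}$ need not be $\QQ$-Cartier. We write $(X_\pp,L_\pp)$ for the reduction at a prime $\pp$. A \emph{metric} $h$ is a smooth hermitian metric of real type on $L(\mathbb C)$ with positive curvature form $\omega_h$, and $\overline L=(L,h)$.
\end{Notation}

\begin{Def}[{\cite[Definition 2.4]{OFal}, up to a constant factor}]\label{hK}
The \emph{Arakelov K-energy} is
\[
h_K(X,L,h)=\frac{1}{[F':\QQ](L_\eta^n)}\biggl\{-\frac{n(L_\eta^{n-1}\cdot K_{X_\eta})}{(n+1)(L_\eta^n)}\,\overline L^{\,n+1}+\overline L^{\,n}\cdot\overline{K_{X/\OO_{F'}}}\biggr\},
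\]
where the canonical bundle is metrized by $\omega_h^n$. The last product is the height of the divisor of a rational $n$-form plus the usual archimedean integral.
\end{Def}

\begin{Conj}[Arithmetic Yau--Tian--Donaldson conjecture \cite{OFal,HO}]\label{aYTD}
A metrized model $(X,L,h)$ minimizes $h_K$ among the metrized models over all finite extensions of $F$ if and only if
\begin{enumerate}
\item every reduction $(X_\pp,L_\pp)$ is K-semistable, and
\item $\omega_h$ has constant scalar curvature.
\end{enumerate}
\end{Conj}

Odaka \cite{OFal} proved minimality for certain models of K\"ahler--Einstein varieties, and Andreasson and Berman \cite{AB2} studied a logarithmic version for arithmetic surfaces. Hattori and Odaka \cite[Theorem 3.1]{HO} proved minimality under (ii) when $K_X$ is $\QQ$-Cartier and the reductions are locally F-pure and \emph{specially} K-semistable. The last condition asks that $K_{X_\pp}+\delta^FL_\pp$ be nef and that $(X_\pp,L_\pp)$ be J-semistable with respect to it, where $\delta^F$ is their Frobenius $\delta$-invariant.

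The geometric counterpart of the conjecture is CM minimization over complex curves. There, sufficiency was proved for Fano varieties (see \cite{BX}), and by Hattori \cite{H22} for specially K-semistable fibers and for cscK fibers with discrete automorphism group. Towards necessity, Ohno \cite{Ohno} obtained slope semistability, and Frey \cite{Frey} recently obtained K-semistability in the Fano case.

\begin{Thm}[Main Theorem ($=$ Theorem \ref{main})]
In the setting of Notation \ref{not.ar}, Conjecture \ref{aYTD} is true. Moreover, for a model with reduced fibers, the optimal linear growth rate of $h_K$ under changes of the model above $\pp$ equals the K-stability threshold of the geometric reduction at $\pp$.
\end{Thm}

Like the conjecture, the theorem does not assert that a minimizer exists.

As in \cite{BX,H22,HO}, a second model induces a filtration on the section ring of $X_\pp$. The change of $h_K$ is its Donaldson--Futaki invariant. The filtration need not be finitely generated, so K-semistability does not apply to it directly. Most of the paper is spent on removing this obstacle, which was pointed out in \cite[\S1.3]{H22}.

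\begin{Thm}[see Theorem \ref{filt}]
On a reduced, equidimensional, K-semistable polarized scheme over a finite field, every filtration whose weight function has a two-term expansion has nonnegative Donaldson--Futaki invariant.
\end{Thm}

For complex manifolds, the related problem of regularizing the non-archimedean entropy was solved by Trusiani \cite{Tru}, after a reduction by Li \cite{Li}. That solution uses resolution of singularities, multiplier ideals and Jacobian ideals in characteristic zero. We follow the same two-step plan with different tools. The envelopes in our first step are analogues of the log discrepancy models of Darvas and Zhang \cite{DZ}. Our second step is an algebraic version, with Hasse derivatives, of the Kiselman--Demailly regularization \cite{Dem}. We compare weights with entropy by means of the Frobenius push-forward, whose role in Riemann--Roch is familiar from \cite{PR}.

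\section{Preliminaries}

Subsection \ref{Kst.sec} reviews standard material. The other three subsections contain the positive characteristic results needed in \S\ref{main.sec}.

\subsection{Review of K-stability}\label{Kst.sec}

\subsubsection{Filtrations $($\cite{Don,BHJ,H22}$)$}
Let $(Z,L)$ be an $n$-dimensional polarized projective scheme over a field $k$. For sufficiently divisible $m$ put $S_m=H^0(Z,mL)$, so that $\dim S_m=a_0m^n+a_1m^{n-1}+\cdots$. Put $\bar s=2a_1/a_0$.

\begin{Def}
A \emph{filtration} $\FF$ is a multiplicative family of subspaces $\FF^\lambda S_m$, decreasing and left continuous in $\lambda\in\mathbb R$, whose jumping numbers on $S_m$ are $O(m)$. Let $w_\FF(m)$ be their sum, with multiplicities, and let $\lambda_\FF(m)$ be the largest one. We call $\FF$ \emph{good} if $w_\FF(m)=b_0m^{n+1}+b_1m^n+o(m^n)$, and then set
\[
\DF(\FF)=\frac{\bar s\,b_0-2b_1}{a_0},\qquad J(\FF)=\limsup_m\frac{\lambda_\FF(m)}m-\frac{b_0}{a_0}\ge0 .
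\]
A \emph{test configuration} is a filtration with integral jumps whose Rees algebra $\bigoplus_{m,\lambda\in\ZZ}t^{-\lambda}\FF^\lambda S_m$ is finitely generated. It is good. We call $(Z,L)$ \emph{K-semistable} if $\DF\ge0$ on all test configurations.
\end{Def}

Both invariants are unchanged by the shift $\lambda\mapsto\lambda+cm$, and both are multiplied by $d$ when all jumping numbers are. Replacing $L$ by $rL$ preserves $\DF$ and multiplies $J$ by $r$.

\begin{Notation}[Positive characteristic setup]\label{not.p}
For the rest of this section, $k$ is finite of characteristic $p$, the scheme $Z$ is reduced of pure dimension $n\ge1$, and $L$ is very ample. Put $V=(L^n)$ and $N=n+1$. Let $\tZ$ be the normalization and $\tS=\bigoplus_mH^0(\tZ,mL)$. Let $\mathfrak n$ be the radical ideal of the non-normal locus of $Z$. Put $\rr=\mathfrak n\OO_{\tZ}$, with zero set $B\subset\tZ$.

Unless its location is specified, a \emph{divisor} is a $\QQ$-Cartier $\QQ$-divisor on a normal projective modification of $\tZ\times\PP^1$, identified with its pull-backs. The coordinate on $\PP^1$ is $t$. Constructions with function fields are made on each component separately.
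\end{Notation}

\subsubsection{Fubini--Study functions $($\cite{BHJ,BJ}$)$}
Let $\tZ^{\rm an}$ be the Berkovich space for the trivial norm on $k$. It is compact, and it is metrizable because $\tS$ is countable. A point $v$ gives each homogeneous $f\in\tS$ a value $v(f)\in[0,\infty]$, computed in a local trivialization of $L$. Let $\Val\subset\tZ^{\rm an}$ consist of the valuations of the function fields of the components. The valuations $c\ord_E$ with $c\in\QQ_{\ge0}$ are called \emph{divisorial}. We extend $v\in\Val$ by $v(\sum f_it^i)=\min(v(f_i)+i)$. Every divisor $C$ then gives a continuous function $v(C)$ on $\Val$.

Consider a finite maximum $u=\max_i(\lambda_i-c_iv(f_i))$, with $\lambda_i\in\QQ$, $c_i\in\QQ_{>0}$ and $f_i\in\tS$ homogeneous. It has \emph{degree at most $d$} if $c_i\deg f_i\le d$ for all $i$. Degrees add under sums. An \emph{FS function} is $\max(c,u)$, where $c\in\QQ$ and $u$ has degree at most one. We can always arrange $c_i=1/m$ and $f_i\in\tS_m$. On each component, an FS function is largest at the trivial valuation. Put
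\[
\HH=\{\text{FS functions }\max(0,u)\text{ in which every }f_i\text{ vanishes on }B\}.
\]
A \emph{PL function} is a $\QQ$-linear combination of FS functions.

We use the following facts from \cite{BHJ} and \cite[\S\S2--3]{BJ}. They hold in any characteristic, and pass from $\bar k$ to $k$ by Galois invariance.

PL functions are dense in $C^0(\tZ^{\rm an})$, and divisorial valuations are dense in $\tZ^{\rm an}$. A PL function $u$ equals $v(D_u)$ for a unique $\mathbb G_m$-invariant divisor $D_u$ over $t=0$. Put $M_u=L+D_u$. The space $H^0(mM_u)$ is spanned by the $t^{-\lambda}f$ with $\lambda\in\ZZ_{\ge0}$, $f\in\tS_m$ and $v(f)+mu(v)\ge\lambda$ for all $v$. If $\psi\ge0$ is FS, then $M_\psi$ is semiample.

For an FS function $\psi$, the same condition with $\lambda\in\ZZ$ defines a normal finitely generated Rees algebra $\mathcal R_\psi$. Let $Y_\psi\to\PP^1$ be the compactified test configuration of $\tZ$ that it defines. Each component $E$ of the central fiber, of multiplicity $b_E$, satisfies $\ord_E=b_Ev_E$ with $v_E$ divisorial. Put
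\[
\MA(\psi)=\sum_Eb_E(M_\psi^n\cdot E)\,\delta_{v_E},\qquad \En(\psi)=M_\psi^N/N .
\]
The measure $\MA(\psi)$ has mass $V$, and for FS functions we have
\begin{equation}\label{conc}
\int(\psi'-\psi)\MA(\psi')\le\En(\psi')-\En(\psi)\le\int(\psi'-\psi)\MA(\psi).
\end{equation}

For a prime divisor $D\subset\tZ$, let $\En_D(\psi)$ be the degree of $M_\psi^n$ on the strict transform of $D\times\PP^1$. It is increasing in $\psi$, vanishes at $0$, and changes by $O(|c|)$ when a constant $c$ is added. Let $\bb$ be an ideal on $\tZ$ that is nonzero on each component. Let $[\bb]$ be the divisor it defines, and put $\En_\bb=\sum_D\ord_D(\bb)\En_D$. Pushing forward to $Y_\psi$ gives
\begin{equation}\label{proj}
[\bb]\cdot M_\psi^n=\En_\bb(\psi)+\int v(\bb)\MA(\psi).
\end{equation}
For $a\in\QQ_{>0}$ put $[\bb]_a=[\bb]-D_{\min(v(\bb),a)}$, so that $0\le[\bb]_a\le[\bb]$. The same notation applies to effective Cartier divisors on $\tZ$.

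\subsubsection{Volumes}
We need three known results. They reduce to the case of varieties over an algebraically closed field.
\begin{itemize}
\item[(V1)] Let $W_\bullet$ be a graded linear series on a reduced projective scheme of pure dimension $d$ over a perfect field, with moving parts $N_m$. Then $\limsup d!\dim W_m/m^d\le\sup N_m^d/m^d$ (Fujita approximation, \cite{LM,KK}).
\item[(V2)] If $M,M'$ are nef, then $\vol(M-M')\ge M^N-NM^n\cdot M'$ (Siu).
\item[(V3)] If $M$ is nef and big, then $\vol(G)\,(M^N)^n\le\max(0,G\cdot M^n)^N$ on each component (Khovanskii--Teissier).
\end{itemize}
For (V2) and (V3) in any characteristic see \cite{Cut}. The first two parts of the next lemma follow \cite{BFJ}.

\begin{Lem}\label{vol}
Fix a divisor $C$ and a number $T$.
\begin{enumerate}
\item We have $\vol(M_\psi+sC)\ge M_\psi^N+Ns\,C\cdot M_\psi^n-O(s^2)$, uniformly for FS functions $0\le\psi\le T$.
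\item Let $\psi_i\le\psi_i'$ be uniformly bounded FS functions with $\En(\psi'_i)-\En(\psi_i)\to0$. Then $C\cdot(M_{\psi_i'}^n-M_{\psi_i}^n)\to0$.
\item For a PL function $u\ge0$, we have $\vol(M_u)=\sup\{M_\psi^N:\psi\in\HH,\ \psi\le u\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (i), write $C$ as a difference of nef divisors and use (V2). The mixed intersection numbers that occur are bounded by those with $M_T$ in place of $M_\psi$.

For (ii), we may add a constant and assume $\psi_i\ge1$. By (V3), the estimate (i) is then an equality up to $O(s^2)$. Use $\vol(M_{\psi_i}+sC)\le\vol(M_{\psi_i'}+sC)$ for small $s$ of both signs.

For (iii), the moving part of $H^0(mM_u)$ is $mM_\psi$ for an FS function $0\le\psi\le u$. So (V1) gives the formula with the supremum over all such $\psi$. Choose $f_0\in\tS_c$ vanishing on $B$ and on no component of $\tZ$. Then
\begin{equation}\label{cut}
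\psi^{(l)}=\max\Bigl(0,\frac{l\psi-v(f_0)}{l+c}\Bigr)
\end{equation}
lies in $\HH$ and is at most $\psi$. The divisor $(l+c)M_{\psi^{(l)}}-lM_\psi$ is $\QQ$-linearly equivalent to an effective one. Hence $M_{\psi^{(l)}}^N\to M_\psi^N$.
\end{proof}

Call an increasing sequence $P=(\varphi_j)$ of FS functions \emph{admissible} if $0\le\varphi_j\le T$ for some integer $T$, and $M_{\varphi_j}$ is big on every component for large $j$. By Lemma \ref{vol}(ii), the limit $C\cdot P^n:=\lim C\cdot M_{\varphi_j}^n$ exists for every divisor $C$. In particular, $\MA(\varphi_j)$ converges weakly to a measure $\mu_P$. Put
\begin{gather*}
\En(P)=\lim_j\En(\varphi_j),\qquad J(P)=\lim_j(\max\varphi_j)-\En(P)/V,\\
\ell_P(\bb)=\inf_a\,[\bb]_a\cdot P^n=[\bb]\cdot P^n-\int v(\bb)\,d\mu_P .
\end{gather*}
From \eqref{proj} we get
\begin{equation}\label{ell}
0\le\lim_j\En_\bb(\varphi_j)\le\ell_P(\bb).
\end{equation}
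So each of the countably many functions $v(\bb)$ is $\mu_P$-integrable, and $\mu_P$ is carried by $\Val$. Therefore, whenever $\MA(\theta_l)\to\mu_P$ weakly, the portmanteau theorem gives
\begin{equation}\label{fatou}
\liminf_l\int u\MA(\theta_l)\ge\int u\,d\mu_P\quad\text{for every continuous }u\colon\Val\to[0,\infty).
\end{equation}
Finally, for small $\gamma>0$ we have, uniformly in $j$ and $a$,
\begin{equation}\label{drop}
\vol(M_{\varphi_j}-\gamma[\bb]_a)\le N\En(P)-N\gamma\,\ell_P(\bb)+O(\gamma^2).
\end{equation}
Indeed, the left side increases with $j$, so we may apply (V3) on each component and let $j\to\infty$.

\subsection{Log discrepancies in positive characteristic}

Let $Y$ be a normal projective variety of dimension $d$ over $k$, with function field $\mathbb K$. A \emph{$p$-basis} is a separating transcendence basis $y=(y_1,\dots,y_d)$. The monomials $y^\gamma$ with $0\le\gamma_i<p$ form a basis of $\mathrm{Fr}_*\mathbb K$, which is $\mathbb K$ with the scalar action $a\cdot f=a^pf$.

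Fix a $p$-basis $z$, and number its monomials $e_1,\dots,e_{p^d}$. On a suitable normal projective modification $Y'$, the sheaf $\mathrm{Fr}_*\OO_Y$ generates a locally free submodule $\mathcal E\subset\mathrm{Fr}_*\OO_{Y'}$, and the $\mathcal E_i=\mathcal E\cap\langle e_1,\dots,e_i\rangle$ are subbundles. Write $\mathcal E_i/\mathcal E_{i-1}=\OO(C_i)e_i$, and define $C_Y$ by
\begin{equation}\label{CY}
\sum_iC_i=\tfrac12\,p^{d-1}(p-1)\,C_Y .
\end{equation}

\begin{Lem}\label{det}
The divisor $C_Y$ increases when $Y$ is replaced by a modification. Its push-forward to $Y$ is $\dv(dz)$, where $dz=dz_1\wedge\dots\wedge dz_d$. If a $p$-basis $y$ is regular at the center on $Y$ of a valuation $v$, then $v(C_Y)\ge v(dz/dy)$.
\end{Lem}

\begin{proof}
The first assertion holds because $\mathcal E$ increases. In $\mathbb K\otimes_{\mathbb K^p}\mathbb K$, the bases $1\otimes y^\gamma$ and $(1\otimes y-y\otimes1)^\gamma$ differ by a unipotent matrix. Filter this algebra by the powers of the ideal of the diagonal. On the graded algebra, which is a truncated symmetric algebra, the change from $z$ to $y$ is induced by the Jacobian matrix. Its determinant is a character of $GL_d$ of degree $\sum|\gamma|=dp^d(p-1)/2$. So the determinant of $(y^\gamma)$ with respect to $(z^\gamma)$ over $\mathbb K^p$ is $(dy/dz)^{p^d(p-1)/2}$.

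If $y$ is regular at a point, then the $y^\gamma$ lie in $\mathcal E$ there. If $y$ is an \'etale coordinate system, they form a basis. This proves the other two assertions.
\end{proof}

Fix a $p$-basis $z$ on $\tZ$, and put $\omega=dz$ and $K_0=C_{\tZ}$. On modifications of $\tZ\times\PP^1$ we use $(z,t)$. Then $C_{\tZ\times\PP^1}=K_0-2(\tZ\times\infty)$. For $v\in\Val$ on a function field $K$, and a $p$-basis $x$ of $K$, put $d\log x=\bigwedge_idx_i/x_i$ and
\begin{gather*}
A_x(v)=v(\omega/d\log x)-v(K_0),\qquad A(v)=\sup_xA_x(v),\\
\rho_x(v)=\sup_{i,\ f\ne0}\bigl(v(f)-v(x_i\,\partial f/\partial x_i)\bigr)\ge0 .
\end{gather*}
The function $A$ is lower semicontinuous on $\Val$. It is a variant of Temkin's K\"ahler seminorm \cite{Tem} and of Canton's log discrepancy \cite{Can}.

For a power $q$ of $p$, each $f\in K$ has a unique \emph{expansion of level $q$}, namely $f=\sum_{0\le\gamma_i<q}f_\gamma^qx^\gamma$. Let $\Theta\colon K\to K[[\xi_1,\dots,\xi_n]]$ be the Taylor homomorphism with $\Theta(x_i)=x_i(1+\xi_i)$, and write $\Theta f=\sum_\alpha(\Delta_\alpha f)\xi^\alpha$. Then
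\begin{equation}\label{hasse}
\Delta_\alpha f=\sum_\gamma\binom\gamma\alpha f_\gamma^qx^\gamma\quad(q>|\alpha|),\qquad
\Delta_\alpha\Delta_\beta\in\sum_{|\gamma|\le|\alpha|+|\beta|}\ZZ\,\Delta_\gamma .
\end{equation}
We say that $x$ is \emph{adapted} to a prime divisor $E$ over $\tZ$ if $x_1$ is a uniformizer at $E$ and $x_2,\dots,x_n$ restrict to a $p$-basis of $k(E)$.

\begin{Lem}\label{taylor}
Put $\rho=\rho_x(v)$.
\begin{enumerate}
\item $A_x(v)+\rho\le A(v)\le A_x(v)+n\rho$.
\item $v(f)-nq\rho\le\min_\gamma v(f_\gamma^qx^\gamma)\le v(f)$, and $v(\Delta_\alpha f)\ge v(f)-np|\alpha|\rho$.
\item If $x$ is adapted to $E$, then $\rho_x(\ord_E)=0$ and $A(\ord_E)=A_x(\ord_E)\ge1$, with equality if $E\subset\tZ$. For any $x$, the function $\rho_x$ is finite at divisorial valuations.
\item On a given modification of $\tZ$, the maps $f\mapsto f_\gamma$ and $\Delta_\alpha$ preserve the local rings of all but finitely many prime divisors.
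\end{enumerate}
\end{Lem}

\begin{proof}
For another $p$-basis $x'$, the ratio $d\log x'/d\log x$ is a determinant whose entries have value at least $-\rho$. If $x'$ is obtained by replacing $x_i$ with $f$, the ratio is $(x_i/f)\,\partial f/\partial x_i$. This gives (i).

For $q=p$, the projection onto the term $f_\gamma^px^\gamma$ is $\prod_i(1-(x_i\partial/\partial x_i-\gamma_i)^{p-1})$. It lowers values by at most $n(p-1)\rho$. By induction the loss at level $q$ is at most $n(q-1)\rho$. Using \eqref{hasse} with $|\alpha|<q\le p|\alpha|$ completes (ii).

If $x$ is adapted to $E$, the $x_i\partial/\partial x_i$ preserve every power of the ideal of $E$, and $A_x(\ord_E)=1+\ord_E(\omega)-\ord_E(K_0)$. So (iii) follows from (i) and Lemma \ref{det}. Assertion (iv) holds wherever $x$ is an \'etale coordinate system.
\end{proof}

For $\rho>0$, consider the subring of those $f\in K$ with $v(\Delta_\alpha f)+\rho|\alpha|\to\infty$ as $|\alpha|\to\infty$. By Gauss's lemma,
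\begin{equation}\label{gauss}
v^\rho(f)=\min_\alpha\bigl(v(\Delta_\alpha f)+\rho|\alpha|\bigr)
\end{equation}
is a valuation on it. By \eqref{hasse}, this ring is stable under the $\Delta_\beta$. If its fraction field is $K$, then $v^\rho\in\Val$, and \eqref{hasse} gives $\rho_x(v^\rho)\le\rho$.

The next lemma takes the place of resolution of singularities.

\begin{Lem}\label{approx}
Let $v\in\Val$ with $A(v)<\infty$, and let $\delta>0$. There is a divisorial $w$ with $A(w)\le A(v)+\delta$ and $|\psi(w)-\psi(v)|\le\delta$ for every FS function $\psi$. In particular, $A\ge0$ on $\Val$.
\end{Lem}

\begin{proof}
Let $\epsilon>0$ be rational. Choose $x$ with $A_x(v)\ge A(v)-\epsilon$, so that $\rho_x(v)\le\epsilon$. Put $\rho=(n+2)p\epsilon$, and take divisorial valuations $v_i\to v$. Let $G$ be an effective Cartier divisor on the component of $v$. By Lemma \ref{taylor}, the level $q$ coefficients $f_\gamma$ of all $f\in H^0(qG)$, for all $q$, have uniformly bounded poles. Since $k$ is finite, they form a finite set $\mathcal V_G$.

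Fix $f\in H^0(G)$. A term of level $q'q_0$ of $f$ has the form $(g_\gamma^{q_0}x^\gamma)^{q'}x^{\gamma'}$, with $g\in\mathcal V_G$ and $0\le\gamma'_l<q'$. Its $v_i$-value divided by $q'q_0$ is at least
\[
q_0^{-1}\Bigl(v_i(g_\gamma^{q_0}x^\gamma)-\sum_l|v_i(x_l)|\Bigr).
\]
For fixed $q_0$ these are finitely many sequences, and their limits are at least $-n\epsilon-O(1/q_0)$. So for a suitable $q_0$ and all large $i$, every term of every level $q\ge q_0$ has $v_i$-value at least $-(n+1)\epsilon q$. By \eqref{hasse},
\[
v_i(\Delta_\alpha f)+\rho|\alpha|\ge p\epsilon|\alpha|\qquad(|\alpha|\ge q_0).
\]
Applying this to generators of $K$ shows that $w_i=v_i^\rho\in\Val$ for large $i$. Applying it to any $f$ shows that $w_i(f)\to v^\rho(f)$, which equals $v(f)$ by Lemma \ref{taylor}(ii). Hence
\[
\limsup A(w_i)\le A_x(v)+n\rho\le A(v)+n\rho .
\]

The valuation $w_i$ is divisorial. Indeed, the Gauss extension of $v_i$ to $K(\xi)$ with $\xi_l\mapsto\rho$ is divisorial. The map $\Theta$ embeds $K$ in a finite extension of $K(\xi)$ inside its completion, and $w_i$ is the induced valuation. Divisorial valuations remain divisorial (possibly trivial) under finite extension and under restriction to a subfield.

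Finally, let $G=\dv\zeta$ with $\zeta\in\tS_1$, and let $f\in\tS_m$ be nonzero on our component. Apply Lemma \ref{taylor}(ii), for both $v$ and $w_i$, to $(f/\zeta^m)^{\lfloor q/m\rfloor}\in H^0(qG)$. Dividing by $q$ and letting $q\to\infty$ gives
\[
\frac{|(v-w_i)(f/\zeta^m)|}{m}\le n\rho+\max_{0\ne g\in\mathcal V_G}|(v-w_i)(g)|+\sum_l|(v-w_i)(x_l)| .
\]
The right side does not depend on $f$ or $m$, and it tends to $n\rho$. Also $w_i(\zeta)\to v(\zeta)$. So $w=w_i$ works for small $\epsilon$ and large $i$.
\end{proof}

\begin{Lem}\label{tc}
Each $\psi\in\HH$ defines a test configuration $\FF_\psi$ of $(Z,L)$ with $J(\FF_\psi)=\max\psi-\En(\psi)/V$ and
\[
V\DF(\FF_\psi)\le K_0\cdot M_\psi^n+\int A\MA(\psi)+\bar s\,\En(\psi)+V .
\]
\end{Lem}

\begin{proof}
After taking powers, $\psi=\max(0,\max_i(\lambda_i-v(f_i))/m_0)$, with $\lambda_i\in\ZZ_{>0}$ and with $f_i\in\tS_{m_0}$ in the conductor of $\tZ\to Z$. We use only degrees divisible by $m_0$. The algebra $\mathcal R_\psi$ is finite over $S[t][t^{-\lambda_i}f_i]$. Hence $\mathcal R_\psi\cap S[t^{\pm1}]$ is finitely generated, and it defines $\FF_\psi$.

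By the same finiteness, there is $\lambda_0$ such that $f$ lies in the conductor whenever $t^{-\lambda}f\in\mathcal R_\psi$ and $\lambda\ge\lambda_0$. As $\dim\tS_m/S_m=O(m^{n-1})$, we get
\[
w_{\FF_\psi}(m)=h^0(mM_\psi)-\dim\tS_m+O(m^{n-1}).
\]
All jumping numbers are nonnegative, so $h^0(mM_\psi)=\chi(Y_\psi,mM_\psi)$ for large $m$. Riemann--Roch on normal varieties \cite[Theorem A.1]{BHJ} now gives $n!\,b_0=\En(\psi)$ and $-2\,n!\,b_1=K_{Y_\psi}\cdot M_\psi^n+2V$.

Take $K_{Y_\psi}=\dv(\omega\wedge dt)$. Away from $t=0$ it agrees with the push-forward of $K_0-2(\tZ\times\infty)$. For a component $E$ over $t=0$, the valuation $\ord_E$ is monomial in $(x_1,t)$, where $x$ is adapted to the divisor of $v_E$ (and arbitrary if $v_E$ is trivial). So $d\log x\wedge dt/t$ has a simple pole along $E$, and
\[
\ord_E(\omega\wedge dt)-\ord_E(K_0)=b_E(A(v_E)+1)-1 .
\]
The inequality follows.
\end{proof}

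\subsection{Frobenius estimate for the weights}

For an admissible sequence $P$, put
\[
\mathcal M(P)=\frac1V\Bigl(K_0\cdot P^n+\int A\,d\mu_P+\ell_P(\rr)+\bar s\,\En(P)\Bigr).
\]
In what follows we allow additive errors depending only on $n$. Homogeneity will remove them at the end.

\begin{Prop}\label{frob}
Let $\FF$ be a good filtration, defined for all $m$, with jumping numbers in $[m,Tm]$ for an integer $T$. Define an admissible sequence $P$ by
\[
\varphi_j=\frac1{j!}\max\{\lambda-v(f):\lambda\in\ZZ,\ f\in\FF^\lambda S_{j!}\}.
\]
Then $J(P)=J(\FF)$ and $\mathcal M(P)\le\DF(\FF)+n+2$.
\end{Prop}

\begin{proof}
Write $M_j=M_{\varphi_j}$ and $W_m=\bigoplus_{\lambda\in\ZZ_{\ge0}}t^{-\lambda}\FF^\lambda S_m\subset H^0(mM_m)$. Then
\[
w_\FF(m)\le\dim W_m\le w_\FF(m)+\dim S_m .
\]
The series $W_{j!}$ contains $S_{j!}$ and $t^{-1}S_{j!}$, so it maps $Z\times\PP^1$ birationally onto its image. Its moving part is $j!M_j$. Counting the elements of its powers gives $n!\,b_0\ge\En(P)$.

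Restrict $W_m$ to $V(\mathfrak n)\times\PP^1$. An element $t^{-\lambda}f$ of the kernel satisfies
\[
v(f)-\lambda+m\varphi_m(v)\ge\max(0,v(\rr)-mT).
\]
So the kernel lies in $H^0(G_m)$, where $G_m=mM_m-[\rr]_{mT}$.

Let $\Gamma$ be an $(n-1)$-dimensional component of $V(\mathfrak n)$. Since $Z$ is not normal along $\Gamma$, Nakayama's lemma gives $\sum_{D\to\Gamma}\ord_D(\rr)[k(D):k(\Gamma)]\ge2$. Hence the degrees of the moving parts of $W_m$ on the various $\Gamma\times\PP^1$ add up to at most $\frac12m^n\En_\rr(\varphi_m)$. Smaller components contribute $O(m^{n-1})$ to the dimension. By (V1) and \eqref{ell},
\begin{equation}\label{nn}
\dim W_m\le h^0(G_m)+\bigl(\tfrac12\ell_P(\rr)+o(1)\bigr)m^n/n! .
\end{equation}

\begin{claim}\label{c1}
For each normal projective modification $Y$ of $\tZ\times\PP^1$,
\[
h^0(G_m)\le\vol(G_m)/N!-\bigl(\tfrac12C_Y\cdot P^n-o(1)\bigr)m^n/n! .
\]
\end{claim}

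\begin{proof}
Take $Y'$, $\mathcal E_i$ and $C_i$ as in \eqref{CY}. Choose an effective very ample $H$ on $Y'$ such that each $H_i=C_i+H$ is very ample and each map $H^0(\mathcal E_i(H))\to H^0(H_i)$ is onto. Let $G=qG_m$, where $q$ is a power of $p$. The products $f^pe$, with $f\in H^0(G-H)$ and $e\in H^0(\mathcal E(H))$, lie in $H^0(pG)$. Filtering their span by the flag gives
\[
h^0(pG)\ge\sum_{i=1}^{p^N}\dim\bigl(H^0(G-H)\cdot H^0(H_i)\bigr).
\]
Extend scalars to an uncountable algebraically closed field, and take very general $\Gamma\in|H|$ and $\Gamma_i\in|H_i|$. Restricting to them gives
\begin{align*}
h^0(G-H)&=h^0(G)-\dim H^0(G)|_\Gamma,\\
\dim\bigl(H^0(G-H)\cdot H^0(H_i)\bigr)&\ge h^0(G-H)+\dim H^0(G-H)|_{\Gamma_i}.
\end{align*}
The space $H^0(G)$ lies in the degree $qm$ part of the graded series $\bigl(\bigcup_jH^0(lM_j)\bigr)_l$. By (V1),
\[
\dim H^0(G)|_\Gamma\le(H\cdot P^n+o(1))(qm)^n/n! .
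\]
For fixed $j$, choose $c$ and $f_0\in H^0(cM_j-[\rr]-H)$ that is nonzero on every component. For large $m$, the space $H^0(G-H)$ contains $f_0^qH^0(q(m-c)M_j)$. The semiample big divisor $M_j$ defines a birational map on $\Gamma_i$. Since $j$ is arbitrary,
\[
\dim H^0(G-H)|_{\Gamma_i}\ge(H_i\cdot P^n-o(1))(qm)^n/n! .
\]
Both error terms tend to zero as $m\to\infty$, uniformly in $q$. With \eqref{CY} we obtain
\[
\frac{h^0(pqG_m)}{(pq)^N}\ge\frac{h^0(qG_m)}{q^N}+\frac{p-1}{pq}\bigl(\tfrac12C_Y\cdot P^n-o(1)\bigr)\frac{m^n}{n!}.
\]
Summing over $q=1,p,p^2,\dots$ proves the claim.
\end{proof}

Combine \eqref{nn}, Claim \ref{c1}, and \eqref{drop} with $\gamma=1/m$. This gives
\[
n!\,w_\FF(m)\le\En(P)m^N-\tfrac12\bigl(C_Y\cdot P^n+\ell_P(\rr)-o(1)\bigr)m^n .
\]
Hence $n!\,b_0=\En(P)$, which gives $J(P)=J(\FF)$, and
\begin{equation}\label{dfY}
V\DF(\FF)\ge C_Y\cdot P^n+\ell_P(\rr)+\bar s\,\En(P).
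\end{equation}

Now let $Y$ run through a cofinal sequence of $\mathbb G_m$-equivariant modifications that are isomorphisms away from $t=0$. The divisors $C_Y-C_{\tZ\times\PP^1}$ are effective, lie over $t=0$, and increase. Let $u_Y$ be the corresponding functions on $\Val$.

Given $v$ and a $p$-basis $x$, put $y_i=x_it^{-\lfloor v(x_i)\rfloor}$, so that $0\le v(y_i)<1$. The $y_i$ are regular at the center of $v$ on some $Y$. To see this, write $y_i$ as a ratio of two sections homogeneous in $t$, and blow up the ideal generated by them and a high power of $t$. Lemma \ref{det}, applied to $(y,t)$, gives $u_Y(v)\ge A_x(v)-n$. So $\sup_Yu_Y\ge A-n$. By \eqref{fatou} and monotone convergence,
\[
\sup_YC_Y\cdot P^n\ge K_0\cdot P^n-2V+\int(A-n)\,d\mu_P .
\]
Together with \eqref{dfY}, this proves the proposition.
\end{proof}

\subsection{Positive characteristic analogue of \cite{Tru}}

Let $\Sigma$ be a finite set of divisorial valuations containing the trivial ones, and let $g\colon\Sigma\to[1,\infty)$. The set $\{\psi\in\HH:\psi\le g\text{ on }\Sigma\}$ is countable, uniformly bounded, and stable under maxima. Choose an increasing cofinal sequence $Q=(\psi_i)$ in it. By \eqref{cut} with $\psi=1$, this sequence is admissible. We call it the \emph{envelope} of $g$. Write $\nu=\mu_Q$, and let $T$ bound the $\psi_i$.

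\begin{Lem}\label{env}
\begin{enumerate}
\item The measure $\nu$ is supported on $\Sigma$, and $\int\psi_i\MA(\psi_i)\to\int g\,d\nu$. Every FS function $\psi$ satisfies $\En(\psi)\le\En(Q)+\int(\psi-g)\,d\nu$.
\item If an effective Cartier divisor $R$ on $\tZ$ has no component in $B$, then $\lim\En_R(\psi_i)=\ell_Q(R)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Let $u\ge0$ be PL with $u\le g$ on $\Sigma$. By Lemma \ref{vol}(iii),
\[
\vol((1-s)M_{\psi_i}+sM_u)\le N\En(Q)\qquad(0<s<1).
\]
Apply Lemma \ref{vol}(i), let $i\to\infty$, and then let $s\to0$. We get
\[
\int u\,d\nu\le\liminf\int\psi_i\MA(\psi_i)\le TV .
\]
Since $u$ is unconstrained off $\Sigma$, the measure $\nu$ is supported on $\Sigma$, and $\int g\,d\nu\le\liminf\int\psi_i\MA(\psi_i)$. By \eqref{conc},
\[
\En(\psi)\le\En(Q)+\int\psi\,d\nu-\limsup\int\psi_i\MA(\psi_i).
\]
Taking $\psi=\psi_l$ with $l\to\infty$ shows that this upper limit is at most $\int g\,d\nu$. This proves (i).

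(ii) Put $W_m=\bigcup_iH^0(mM_{\psi_i})$. It is spanned by $\tS_m$ and by the $t^{-\lambda}f$ with $\lambda\ge1$, with $f$ vanishing on $B$, and with $v(f)+mg(v)\ge\lambda$ on $\Sigma$.

Let $D$ be a component of $R$. There are $c$ and $y\in H^0(\tZ,cL+D)$, with a pole along $D$, such that $y$ is a multiple of a section vanishing on $B$ and $v(y)+cg(v)\ge0$ on $\Sigma$. (Since $g\ge1$, the last condition is achieved by multiplying by a high power of a section not vanishing on $D$.) Multiplication by $y^l$ embeds the $l$-th graded piece of $W_m$ for $\ord_D$ into $W_{m+cl}|_{D\times\PP^1}$.

Fix a small rational $\gamma>0$. Let $W_m'\subset W_m$ consist of the elements vanishing along $\gamma mR$. By (V1) on each $D\times\PP^1$,
\[
n!\dim(W_m/W'_m)\le\bigl(\gamma\lim\En_R(\psi_i)+O(\gamma^2)+o(1)\bigr)m^N .
\]
On the other hand, $W'_m\subset H^0(m(M_{\psi_i}-\gamma[R]_{T/\gamma}))$ for large $i$. So (V1) and \eqref{drop} give
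\[
n!\dim W'_m\le\bigl(\En(Q)-\gamma\ell_Q(R)+O(\gamma^2)+o(1)\bigr)m^N .
\]
Also $n!\dim W_m\ge(\En(Q)-o(1))m^N$. Letting $\gamma\to0$ gives $\lim\En_R(\psi_i)\ge\ell_Q(R)$. The reverse inequality is \eqref{ell}.
\end{proof}

\begin{Prop}\label{reg}
There are $\theta_l\in\HH$ with $J(\FF_{\theta_l})\to J(Q)$ and
\[
\limsup_l\DF(\FF_{\theta_l})\le\mathcal M(Q)+n+1 .
\]
\end{Prop}

\begin{proof}
We adjoin to the sections defining $\psi_i$ their Hasse derivatives. The gain in energy will control the log discrepancies of the resulting test configuration.

\emph{Step 1: choices independent of $i$.}
Take a normal projective modification $Z'\to\tZ$ on which $K_0$ and $[\rr]$ are defined, and on which each nontrivial $v\in\Sigma$ comes from a prime divisor. Call these divisors, and the strict transforms of the divisorial components of $B$, \emph{marked}. By weak approximation there is a $p$-basis $x$ adapted to every marked divisor. Let $\Delta_\alpha$ act on rational sections of $mL$ through a fixed rational trivialization of $L$.

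By Lemma \ref{taylor}, $\Delta_\alpha$ does not lower the order along a marked divisor. It lowers the order along any given divisor by $O(|\alpha|)$, and it preserves regularity along all but finitely many. So there is an effective very ample $R'$ on $Z'$, without marked components, such that
\[
\dv(\Delta_\alpha f)+|\alpha|R'\ge0\quad\text{for all $\alpha$ and all homogeneous }f\in\tS .
\]
Choose $\tau\in\tS_c$ vanishing on no component of $\tZ$ and on no divisorial component of $B$. We take it to be the product of a section whose divisor on $Z'$ is at least $R'$ and a section vanishing on the remaining components of $B$. Then $\tau^{|\alpha|}\Delta_\alpha f$ lies in $\tS$, and it vanishes on $B$ if $f$ does.

Put $U=\tau H^0(Z',R')\subset\tS_c$, a finite set containing $\tau$. Choose an integer $a\ge\max_\Sigma v(\tau)$, and set
\[
\phi=\max\bigl(-a,\max_{f\in U}(-v(f))\bigr)\le0,\qquad b=1+v(\tau)+\phi=1+\max\bigl(v(R'),v(\tau)-a\bigr).
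\]
Then $\phi$ has degree at most $c$, we have $b=1$ on $\Sigma$, and
\begin{equation}\label{decay}
v(\Delta_\alpha f)+|\alpha|\,b(v)\ge|\alpha|\qquad(f\in\tS\text{ homogeneous},\ v\in\Val).
\end{equation}
In the same way as $R'$, choose an effective Cartier divisor $R''$ on $Z'$, without marked components, with $v(\Delta_\alpha f)\ge v(f)-|\alpha|v(R'')$ for all $f\in U$ and $v\in\Val$.

\emph{Step 2: the regularization.}
Write $\psi=\psi_i$ as $\max(0,\max_j(\lambda_j-v(f_j))/m)$, where the $f_j\in\tS_m$ vanish on $B$ and $\lambda_j\le mT$. Consider the pairs
\[
(u_\kappa,o_\kappa)=\Bigl(\frac{\lambda_j-v(\Delta_\alpha f_j)-|\alpha|b}{m},\ \frac{|\alpha|}m\Bigr),\qquad\kappa=(j,\alpha),
\]
together with one more pair $(0,0)$. For small rational $s>0$ and $v\in\Val$, put
\begin{equation}\label{Psi}
\Psi(v)=\min_{r\ge0}\Bigl(sr+\max_\kappa\bigl(u_\kappa(v)-ro_\kappa\bigr)\Bigr),\qquad
\psi_{i,s}=\max\Bigl(0,\frac{\Psi+s\phi}{1+cs}\Bigr).
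\end{equation}
Let $r(v)$ be a minimizer. By \eqref{decay}, $u_\kappa<0$ when $o_\kappa>T$, so only finitely many $\kappa$ matter.

By linear programming duality, $\Psi$ is the maximum of $\sum_\kappa c_\kappa u_\kappa$ over the probability vectors $(c_\kappa)$ with $\sum c_\kappa o_\kappa\le s$. It suffices to use the vertices of this rational polytope. We have
\[
u_\kappa+o_\kappa\phi=\bigl(\lambda_j-|\alpha|-v(\tau^{|\alpha|}\Delta_\alpha f_j)\bigr)/m,
\]
which has degree at most $1+co_\kappa$. So $\sum c_\kappa u_\kappa+s\phi$ has degree at most $1+cs$. Either it is defined by sections vanishing on $B$, or it equals $s\phi\le0$. Hence $\psi_{i,s}\in\HH$. By \eqref{decay}, $\max\psi_{i,s}\le\max\psi_i$.

\begin{claim}\label{c2}
At each atom $v$ of $\MA(\psi_{i,s})$ we have $\rho_x(v)\le r(v)+b(v)+v(R'')$.
\end{claim}

\begin{proof}
Let $\rho$ be the right side, and put $r=r(v)$. By \eqref{decay}, $w=v^\rho$ is defined and lies in $\Val$. Formula \eqref{gauss}, applied to sections, gives values between $0$ and $v$. In particular their minimum on $\tS_1$ is zero, so they are the normalized values of $w$. Thus $w\le v$ on $\tS$.

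By the choice of $R''$, we have $w=v$ on $U$. Hence $\phi(w)=\phi(v)$ and $b(w)=b(v)$. As $\rho\ge r+b(v)$, formula \eqref{hasse} gives
\[
w(\Delta_\beta f_j)+|\beta|(r+b(v))\ge\min_\gamma\bigl(v(\Delta_\gamma f_j)+|\gamma|(r+b(v))\bigr).
\]
Using this $r$ in \eqref{Psi} at $w$, we get $\psi_{i,s}(w)\le\psi_{i,s}(v)$.

Write $\theta=\psi_{i,s}$. The center of $w$ on $Y_\theta$ is the prime ideal of $\mathcal R_\theta$ spanned by the $t^{-\lambda}f$ with $w(f)+\theta(w)\deg f>\lambda$. It contains $t$. By the two inequalities just proved, it is contained in the corresponding prime for $v$. The latter is minimal over $t$, because $v$ is an atom. So the two centers are the same codimension one point of the normal scheme $Y_\theta$. Since $w(t)=v(t)=1$, we get $w=v$. Therefore $\rho_x(v)=\rho_x(v^\rho)\le\rho$.
\end{proof}

\emph{Step 3: the average of $r$ is small.}
Put $s'=s/(1+cs)$ and
\[
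\psi^0_{i,s}=\frac{\psi_i+s\phi}{1+cs}=\psi_i+s'(\phi-c\psi_i).
\]
This is an FS function. The pairs with $o_\kappa=0$ show that $\psi_{i,s}\ge\psi_{i,s}^0+s'r$. By \eqref{conc},
\[
s'\int r\MA(\psi_{i,s})\le\En(\psi_{i,s})-\En(\psi_{i,s}^0).
\]
On $\Sigma$ the $\Delta_\alpha$ do not lower values, so $\Psi=\psi_i$ there. As $g\ge1$, for small $s$ we get $\psi_{i,s}\le g+s'(\phi-cg)$ on $\Sigma$. Lemma \ref{env}(i) yields
\[
\En(\psi_{i,s})\le\En(Q)+s'\int(\phi-cg)\,d\nu .
\]
Expanding the intersection number gives, uniformly in $i$,
\[
\En(\psi^0_{i,s})=\En(\psi_i)+s'\int(\phi-c\psi_i)\MA(\psi_i)+O(s^2).
\]
By Lemma \ref{env}(i) again, $\limsup_i\int r\MA(\psi_{i,s})=O(s)$.

\emph{Step 4: passing to the limit.}
Choose $s_l\to0$ and $i_l\to\infty$ such that $\theta_l=\psi_{i_l,s_l}$ satisfies $\int r\MA(\theta_l)\to0$. We have $\psi_{i_l}\le\theta_l+O(s_l)$ and $\En(\theta_l)\le\En(Q)+O(s_l)$. Hence $\En(\theta_l)\to\En(Q)$ and $J(\FF_{\theta_l})\to J(Q)$. By Lemma \ref{vol}(ii), $C\cdot M_{\theta_l}^n\to C\cdot Q^n$ for every divisor $C$, and so $\MA(\theta_l)\to\nu$.

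Consider the continuous function $\Phi=A_x-v(\rr)+n(b+v(R''))$ on $\Val$. On $\Sigma$ it equals $A-v(\rr)+n$. At the atoms of $\MA(\theta_l)$, Claim \ref{c2} and Lemma \ref{taylor}(i) give $A\le v(\rr)+\Phi+nr$. Moreover $\Phi\le n+v(C')$, where
\[
C'=\dv(\omega/d\log x)-K_0-[\rr]+n(\dv\tau+R'')
\]
is a divisor on $Z'$. Its coefficient along a divisorial component $D$ of $B$ is $1-\ord_D(\rr)\le0$. So $\Phi\le n+v(R)$ for some $R$ as in Lemma \ref{env}(ii).

By that lemma and monotonicity, $\liminf\En_R(\theta_l)\ge\ell_Q(R)$. Then \eqref{proj} gives $\limsup\int v(R)\MA(\theta_l)\le\int v(R)\,d\nu$. Applying \eqref{fatou} to $n+v(R)-\Phi$, we get $\limsup\int\Phi\MA(\theta_l)\le\int\Phi\,d\nu$. Finally, $\int v(\rr)\MA(\theta_l)\le[\rr]\cdot M_{\theta_l}^n$ by \eqref{proj}. Altogether,
\[
\limsup_l\int A\MA(\theta_l)\le\int A\,d\nu+\ell_Q(\rr)+nV .
\]
Lemma \ref{tc} finishes the proof.
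\end{proof}

\begin{Thm}\label{filt}
Let $(Z,L)$ be a reduced polarized scheme of pure dimension $n\ge1$ over a finite field, and let $\sigma\in\mathbb R$. If $\DF\ge\sigma J$ for all test configurations, then $\DF\ge\sigma J$ for all good filtrations.
\end{Thm}

\begin{proof}
Let $\FF$ be good. After replacing $L$ by a multiple (and $\sigma$ accordingly) and shifting, we are in the setting of Proposition \ref{frob}. Take $P=(\varphi_j)$ from there, and put $\mu=\mu_P$. That proposition shows $\int A\,d\mu<\infty$.

Let $0<\delta<1$. Choose $j\ge1/\delta$ with $\En(P)\le\En(\varphi_j)+\delta V$. There are only countably many divisorial valuations. So there is a finite set $\Sigma$ of them, containing the trivial ones, which provides a valuation $w$ as in Lemma \ref{approx} for all $v$ outside a set of $\mu$-mass at most $\delta V/T$. Let $Q_\delta=(\psi_i)$ be the envelope of $g=\varphi_j+\delta A$ on $\Sigma$, with measure $\nu_\delta$.

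We have $\psi_i\le T$ everywhere, and $\psi_i-\varphi_j\le\delta(A+3)$ off the exceptional set. Apply \eqref{conc} to $\psi_i$ and $\varphi_l\ge\varphi_j$, and let $l\to\infty$. This gives $\En(\psi_i)\le\En(P)+\int(\psi_i-\varphi_j)\,d\mu$. Together with Lemma \ref{env}(i) for $\psi=\varphi_j$, we obtain
\begin{equation}\label{sand}
0\le\delta\int A\,d\nu_\delta\le\En(Q_\delta)-\En(\varphi_j)\le\delta\Bigl(\int A\,d\mu+5V\Bigr).
\end{equation}

By Lemma \ref{env}(i), the function $\max(\psi_i,\varphi_j)$ has energy at most $\En(Q_\delta)$. Compare it with both $\psi_i$ and $\varphi_j$ by Lemma \ref{vol}(ii). We find $C\cdot Q_\delta^n\to C\cdot P^n$ as $\delta\to0$, for every divisor $C$. Since $\ell(\rr)$ is an infimum of such numbers, $\limsup\ell_{Q_\delta}(\rr)\le\ell_P(\rr)$. With \eqref{sand} this gives
\[
\limsup_{\delta\to0}\mathcal M(Q_\delta)\le\mathcal M(P)+5 .
\]
At the trivial valuations $g=\varphi_j$, so \eqref{cut} shows that $\lim_i\max\psi_i=\max\varphi_j$. Hence $J(Q_\delta)\to J(P)$.

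The hypothesis and Proposition \ref{reg} give $\sigma J(Q_\delta)\le\mathcal M(Q_\delta)+n+1$. Letting $\delta\to0$ and using Proposition \ref{frob}, we conclude that
\[
\sigma J(\FF)\le\DF(\FF)+2n+8 .
\]
This holds for every good filtration. Multiply all jumping numbers by $d$, divide the inequality by $d$, and let $d\to\infty$.
\end{proof}

\begin{Cor}\label{desc}
If such a $(Z,L)$ is K-semistable over $k$, then it is K-semistable over $\bar k$.
\end{Cor}

\begin{proof}
A test configuration $\FF_0$ over $\bar k$ is defined over a finite extension $k'$. Let $\varsigma$ generate ${\rm Gal}(k'/k)$. Define filtrations inductively by
\[
\FF_{l+1}^\lambda=\sum_{a+b\ge2\lambda}\FF_l^a\cap\varsigma\FF_l^b .
\]
In each degree there is a basis compatible with both $\FF_l$ and $\varsigma\FF_l$, say with weights $\lambda_i$ and $\lambda_i'$. In that basis $\FF_{l+1}$ has weights $(\lambda_i+\lambda_i')/2$. So the sum of the weights is preserved, while the sum of their squares drops by $\frac14\sum(\lambda_i-\lambda_i')^2$. Hence $\max_i|\lambda_i-\lambda_i'|\to0$ in each degree.

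Each $S_m\otimes k'$ is a finite set, so a subsequence of the $\FF_l$ converges in every degree. The limit is a Galois invariant filtration with the same weight function as $\FF_0$. It descends to $k$, and Theorem \ref{filt} gives $\DF(\FF_0)\ge0$.
\end{proof}

\section{Main theorem and the proof}\label{main.sec}

We return to Notation \ref{not.ar}. Let $(X,L)$ and $(X',L')$ be models over the same field, and let $\pp$ be a prime with uniformizer $\pi$. Let $\mathcal A_m$ and $\mathcal A'_m$ be the localizations at $\pp$ of $H^0(X,mL)$ and $H^0(X',mL')$. Following \cite{BX,H22,HO}, define a filtration of $(X_\pp,L_\pp)$ by
\[
\FF_\pp^\lambda S_m=\text{the image of }\mathcal A_m\cap\pi^{\lceil\lambda\rceil}\mathcal A'_m\text{ in }\mathcal A_m/\pi\mathcal A_m=S_m .
\]
It is good, by Lemma \ref{RR} below.

If $X$ is a model over $F$ with reduced fibers, then its base changes are again models. For a model $X'$ over $F'\supset F$, we compare $X'$ with the base change of $X$ and put
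\[
J_\pp(X',X)=\frac1{[F':\QQ]}\sum_{\pp'\mid\pp}J(\FF_{\pp'})\log\mathrm N\pp' .
\]
The \emph{K-stability threshold} $\sigma_\pp\in[-\infty,\infty]$ is the supremum of the real numbers $\sigma$ such that $\DF\ge\sigma J$ on all test configurations of the geometric reduction at $\pp$.

\begin{Thm}[Main theorem]\label{main}
Let $(X,L,h)$ be a metrized model, which after enlarging $F$ we take to be over $F$.
\begin{enumerate}
\item It minimizes $h_K$ among the metrized models over all finite extensions if and only if every $(X_\pp,L_\pp)$ is K-semistable and $\omega_h$ has constant scalar curvature.
\item Suppose that $X$ has reduced fibers. Fix $\pp$ and $\sigma\in\mathbb R$. The inequality
\[
h_K(X',L',h)\ge h_K(X,L,h)+\sigma J_\pp(X',X)
\]
holds for all models $(X',L')$ over finite extensions that agree with $(X,L)$ away from $\pp$ if and only if $\sigma\le\sigma_\pp$.
\item Suppose that $(X,L,h)$ is a minimizer and that $\sigma_\pp>0$ for all $\pp$. Then every minimizing model $(X',L')$ is a base change of $(X,L)$, up to adding a $\QQ$-linear combination of fibers to $L'$.
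\end{enumerate}
\end{Thm}

\begin{Rem}
By Corollary \ref{desc} and the proof below, K-semistability in (i) may be tested over the residue field or over its algebraic closure. When $X_\pp$ is normal, the test configurations of Lemma \ref{tc} are normal, so the definition by normal test configurations in \cite{HO} gives the same condition. Smoothness of $X_\eta$ is needed only at the archimedean places; the comparisons at finite places use only its normality.
\end{Rem}

\begin{Ex}
\begin{enumerate}
\item An anticanonically polarized model of a Fano manifold, with K-semistable reductions and a K\"ahler--Einstein metric, is a minimizer. This is the case of the conjecture discussed in \cite{AB1}.
\item The models in \cite[Theorem 3.1]{HO} are minimizers, so their reductions are K-semistable by Theorem \ref{main}(i).
\item The hypothesis of \cite[Theorem 3.1]{HO} already fails for $(\PP^1\times\PP^1,\OO(1,2))$ over $\ZZ$. There $\delta^F\le\delta\le1$, so $K+\delta^FL$ is not nef. Our theorem applies to this model. Indeed, passing to initial monomials bounds $w_\FF(m)$ by $m\sum_uG(u/m)$, where $G$ is concave on the moment rectangle, $\int G=b_0$, and $u$ runs over the lattice points of the dilated rectangle. The mean of $G$ over this grid is at most its integral mean, so $\DF\ge0$ in every characteristic.
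\end{enumerate}
\end{Ex}

We need three lemmas. The first is a mixed characteristic form of a formula in \cite{H22}.

\begin{Lem}\label{RR}
For two models over $F$, each $\FF_\pp$ is good, and
\[
h_K(X',L',h)-h_K(X,L,h)=\frac1{[F:\QQ]}\sum_\pp\DF(\FF_\pp)\log\mathrm N\pp .
\]
If $J(\FF_\pp)=0$, then the models agree at $\pp$ up to a rational multiple of the fiber.
\end{Lem}

\begin{proof}
Let $Y$ be a normal projective scheme dominating $X$ and $X'$, with the same generic fiber. We work at one prime. After scaling and adding fibers, $L$ and $L'$ are Cartier and $L'=L+E$ on $Y$, with $E\ge0$ vertical. The metric is unchanged, so the two products in Definition \ref{hK} change by $\log\mathrm N\pp$ times
\[
I_0=E\cdot\sum_{i=0}^nL^iL'^{\,n-i},\qquad I_1=K_Y\cdot E\cdot\sum_{i=0}^{n-1}L^iL'^{\,n-1-i}.
\]
Since $X$ and $X'$ are normal, the higher direct images of $\OO_Y$ on them are supported in subsets of the fibers of dimension at most $n-1$. So the higher cohomology of $mL$ and $mL'$ on $Y$ has length $O(m^{n-1})$, and
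\[
w_{\FF_\pp}(m)={\rm length}(\mathcal A'_m/\mathcal A_m)=\sum_{i=1}^m\chi(E,mL+iE)+O(m^{n-1}).
\]
The scheme $Y$ is Cohen--Macaulay in codimension two. Hence $E$ is Cohen--Macaulay, with dualizing sheaf $\omega_Y(E)|_E$, outside a set of dimension at most $n-2$. Duality then determines the second term of the polynomial $G\mapsto\chi(E,G)$:
\[
\chi(E,G)=\frac{G^n\cdot E}{n!}-\frac{G^{n-1}\cdot(K_Y+E)\cdot E}{2(n-1)!}+(\text{terms of degree}\le n-2).
\]
On summing over $i$, the term with $E^2$ cancels the Euler--Maclaurin correction. We get $b_0=I_0/(n+1)!$ and $b_1=-I_1/(2\,n!)$. By flatness, $\bar s=-n(K_{X_\eta}\cdot L_\eta^{n-1})/(L_\eta^n)$. The formula follows.

The limit of $\lambda_{\FF_\pp}(m)/m$ is the least $\lambda$ for which $E'=L+\lambda X_\pp-L'$ is effective on $Y$. Thus $(n+1)(L_\eta^n)J(\FF_\pp)=E'\cdot\sum_iL^iL'^{\,n-i}$. If this vanishes, then $E'\cdot L'^{\,n}=0$, so $E'$ is exceptional over $X'$. Then $L+\lambda X_\pp$ and $L'$ have the same section ring at $\pp$.
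\end{proof}

\begin{Lem}\label{bc}
Base change followed by normalization does not increase $h_K$. It preserves $h_K$ if all fibers are reduced. If some fiber is not reduced, it strictly decreases $h_K$ for a suitable quadratic extension.
\end{Lem}

\begin{proof}
The base change is $S_2$, is Gorenstein in codimension one, and has normal generic fiber. Its dualizing sheaf is the pull-back of that of $X$. On the normalization, the canonical divisor is this pull-back minus the conductor. The conductor is effective and vertical, so it has positive $L$-degree unless the base change is normal.

If the fibers are reduced, they are generically smooth, so the base change is normal. If $X_\pp$ has a component of multiplicity $b\ge2$, then $\pi=uz^b$ at its generic point, with $u$ a unit. Adjoining $\sqrt\pi$ produces a singular point of codimension one. The fibers of a normal model have no embedded points, so these two cases are exhaustive.
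\end{proof}

\begin{Lem}\label{lift}
Let $X$ have reduced fibers, and let $\FF$ be a test configuration of the geometric reduction at $\pp$. Over some finite extension there is a model $(X',L')$, differing from $(X,L)$ only at one prime $\pp'\mid\pp$, with $\DF(\FF_{\pp'})\le\DF(\FF)$ and $J(\FF_{\pp'})=J(\FF)$.
\end{Lem}

\begin{proof}
After enlarging $F$, we may assume that $\FF$ is defined over the residue field $k$ of $R=\OO_{F,\pp}$. Replace $L$ by a multiple, so that $\mathcal A=\bigoplus\mathcal A_m$ and the Rees algebra of $\FF$ are generated in degree one. Lift a basis of $S_1$ compatible with $\FF$, with weights $\lambda_i$, to a basis $(f_i)$ of $\mathcal A_1$. Write $\mathcal A=R[T_i]/I$. Then ${\rm gr}_\FF S$ is the quotient of $k[T_i]$ by the lowest weight parts of the reductions of finitely many homogeneous $G_a\in I$. Let $w_a$ be the weights of these parts.

Put $F'=F(t)$ with $t^e=\pi$, and $R'=R[t]$. Let $\mathcal A''$ be the $R'$-algebra generated by the $t^{-\lambda_i}f_i$. These generators satisfy the relations $t^{-w_a}G_a(t^{\lambda_i}T_i)$. For large $e$, the relations have coefficients in $R'$ and reduce modulo $t$ to the lowest weight parts above. So $\mathcal A''/t\mathcal A''$ is a quotient of ${\rm gr}_\FF S$.

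Choose monomials $T^\beta$ forming a basis of ${\rm gr}_\FF S_m$. By Nakayama's lemma, the $f^\beta$ form a basis of $\mathcal A_m\otimes R'$, and the $t^{-\lambda\cdot\beta}f^\beta$ form a basis of $\mathcal A''_m$. So $\mathcal A''$ induces exactly the filtration $\FF$.

Normalize ${\rm Proj}\,\mathcal A''$, and glue it to the base change of $X$ away from $\pp'=(t)$. This gives $(X',L')$. Its section ring $\mathcal A'$ is finite over $\mathcal A''$ and has the same generic fiber, so $t^c\mathcal A'\subset\mathcal A''\subset\mathcal A'$ for some $c$. Each jumping number therefore increases by an amount in $[0,c]$. So $b_0$ and $J$ are unchanged, and $b_1$ does not decrease.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (ii). If $\sigma\le\sigma_\pp$, then $\DF\ge\sigma J$ on the test configurations of $X_\pp$ over every finite extension of the residue field. Theorem \ref{filt} and Lemma \ref{RR} give the inequality. If $\sigma>\sigma_\pp$, some test configuration of the geometric reduction has $\DF<\sigma J$. Lemmas \ref{lift} and \ref{RR} then give a model violating the inequality.

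For (i), recall that a change of metric on a fixed model changes $h_K$ by a positive multiple of the Mabuchi K-energy \cite[Proposition 2.8]{OFal}.

Suppose that the reductions are K-semistable and that $\omega_h$ has constant scalar curvature. Then each $X_\pp$ is reduced. Otherwise it would be nonreduced at a generic point, and the powers of the nilradical of its section ring would define a test configuration with $b_0=0$ and $b_1>0$. By Corollary \ref{desc}, the reductions stay K-semistable after every base change.

Let $(X',L',h')$ be any metrized model. By Lemma \ref{bc}, we may assume that both models are over the same field. Then
\[
h_K(X',L',h')\ge h_K(X,L,h')\ge h_K(X,L,h).
\]
The first inequality follows from Lemma \ref{RR} and Theorem \ref{filt} with $\sigma=0$. The second holds because constant scalar curvature metrics minimize the K-energy \cite{BB}.

Conversely, let $(X,L,h)$ be a minimizer. The scalar curvature minus its mean is a conjugation invariant function, so we may vary the potential in this direction. The derivative of the K-energy is a nonzero multiple of the squared $L^2$-norm of this function. Hence the scalar curvature is constant. By Lemma \ref{bc} the fibers are reduced. Part (ii) with $\sigma=0$ gives $\sigma_\pp\ge0$ for every $\pp$, so all reductions are K-semistable. This proves (i).

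In (iii), both inequalities in the last display are equalities. Lemma \ref{RR} and Theorem \ref{filt} then force $J(\FF_{\pp'})=0$ at every prime. The last assertion of Lemma \ref{RR} completes the proof.
\end{proof}

\end{document}
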